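\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\lv}{{\rm lv}}
\newcommand{\dd}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\hd}[1]{\par\bigskip\bigskip\centerline{\bf #1}\par\bigskip\noindent}
\newcommand{\itm}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\pf}{\par\medskip\noindent{\it Proof.} }
\begin{document}
\title[Brieskorn lattices and multiplicity]{Brieskorn lattices do not determine the multiplicity}
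\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct two isolated hypersurface singularities in four variables, of multiplicities two and three, whose Brieskorn lattices are isomorphic compatibly with the higher residue pairings. Their vanishing cohomology groups are also isomorphic as rational mixed Hodge structures with monodromy. Hence neither the multiplicity nor the corank can be recovered from the spectrum, the spectral pairs, the Bernstein-Sato polynomial and the Tjurina number, even taken together. This contrasts with the case of plane curves, where the spectrum alone gives the multiplicity. The proof brings the matrices of a very good section to the same normal form for both singularities.
\end{abstract}
\maketitle

\hd{Introduction}
Let $h:(\C^n,0)\to(\C,0)$ have an isolated critical point with Milnor number $\mu$. Its Brieskorn lattice $H''_h$ \cite{Br} is free of rank $\mu$ over each of the rings $\C\{t\}$ and $\C\{\!\{u\}\!\}$, where $u:=\dd_t^{-1}$. It carries the higher residue pairings $S_K$ of K.~Saito \cite{SK}, and $\Om_h:=H''_h/uH''_h$ is isomorphic to the Jacobian ring. M.~Saito \cite{Sa2}, \cite{Sa4} constructed sections $\si:\Om_h\to H''_h$, strictly compatible with the $V$-filtration, such that
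$$t\si=\si A_0+u\,\si A_1\qquad(A_0,A_1\in{\rm End}_{\C}\,\Om_h).\leqno(0.1)$$
These {\it very good} sections are the initial data for primitive forms. The lattice determines the exponents (that is, the spectrum) and the spectral pairs \cite{St}, \cite{ScSt}, the Bernstein-Sato polynomial \cite{Ma}, and the Tjurina number $\dim H''_h/(uH''_h+tH''_h)$.

One would like to know how much of $h$ can be recovered from these data. The period map defined by $H''_h$ is an immersion on the $\mu$-constant stratum \cite{Sa3}, \cite{He2}. Hertling conjectures that $H''_h$, with the integral Milnor lattice and the Seifert form, determines $h$ up to right equivalence, see \cite{GH}. The first invariant to be tested is the multiplicity. This is the Hodge-theoretic analogue of Zariski's question \cite{Za}, whose original topological form has recently been answered in the negative \cite{O1}, \cite{O2}.

The known results suggest a positive answer. The exponents of a weighted homogeneous polynomial give its weights. The multiplicity is constant in $\mu$-constant families \cite{FP}. For plane curves, Kerner \cite[Corollary 5.1]{Ke} showed that the spectrum determines the multiplicity, although even the spectral pairs do not determine the topological type \cite{SSS}. We show that the answer is negative. Recall that the {\it corank} of $h$ is the corank of its Hessian at $0$.

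\itm{Theorem 1.} {\it There are $a,b,c,\ep,c',\ep'\in\C^*$ and polynomials $\varphi,\psi$, each consisting of at most four terms above the relevant Newton boundary, such that
$$\aligned f&=x^3y^3+x^4y^2+y^{12}+c'x^{24}+\ep'xy^{10}+z^2+w^2+\varphi,\\
g&=a\,(xyw+z^3+x^2z^2+z^2w+y^{12}+b\,x^{12}+c\,w^{12}+\ep\,y^9z)+\psi\endaligned$$
have isolated singularities at $0\in\C^4$ with the following properties.

{\rm(i)} The multiplicity and the corank are $2$ and $2$ for $f$, and $3$ and $4$ for $g$.

{\rm(ii)} There is an isomorphism $H''_f\cong H''_g$ which is linear over $\C\{t\}$ and $\C\{\!\{u\}\!\}$, and preserves the higher residue pairings.

{\rm(iii)} The vanishing cohomology groups of $f$ and $g$ are isomorphic as mixed $\Q$-Hodge structures, compatibly with the monodromy.}

\medskip
In particular $f$ and $g$ have the same spectral pairs and the same Bernstein-Sato polynomial. Both have Milnor number $55$ and Tjurina number $50$.

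\itm{Corollary 1.} {\it For every $n\ges4$ there are isolated singularities in $n$ variables, of multiplicities $2$ and $3$, with isomorphic Brieskorn lattices. For every $r\ges1$ there are isolated singularities in $4r$ variables, of coranks $2r,2r+2,\dots,4r$, with isomorphic Brieskorn lattices.}

\medskip
For the corank, the bound $n\ges4$ and the step $2$ are optimal, see Remark~5.2. If only the spectrum is required to agree, there is a smaller example without parameters, see Example~5.1.

Theorem~1 does not decide Hertling's conjecture. The isomorphisms in (ii) and (iii) are constructed separately, and neither is claimed to respect the integral lattices. Nor do we claim that $f$ and $g$ have the same topological type.

The exponents of $g$ are essentially a sum of the exponents of three plane curves. We exploit an additive relation among such curves, in the spirit of \cite{SSS} and \cite{Ke}, in which one of them is replaced by a node. This creates a quadratic term, see Remark~5.3. The main work is then to match the matrices $A_0$.

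Section~1 reduces the isomorphism problem to one about a symmetric form. Section~2 computes the exponents and some residues. Sections~3 and 4 compare the Brieskorn lattices and the mixed Hodge structures. Section~5 contains the smaller example and some remarks.

\hd{1. Brieskorn lattices and very good sections}
This section fixes the notation, states the known results that are used, and gives a criterion for two Brieskorn lattices to be isomorphic.

\itm{Notation 1.1.} Let $n=4$ and $\om=dx\wedge dy\wedge dz\wedge dw$. The class of $p\,\om$ in $H''_h$ is denoted by $[p]$, and $\Om_h$ is identified with the Jacobian ring. Set $G:=H''_h[\dd_t]$.

All our germs have their exponents in $\frac1{24}\Z$, so we index the $V$-filtration by integers. Put
$$\al_k:=1+k/24,$$
and let $G^k\subset G$ be the generalized eigenspace of $\dd_tt$ for the eigenvalue $\al_k$. Every $\zeta\in G$ has an expansion $\sum_k\zeta_k$ with $\zeta_k\in G^k$, and $V^kG$ is defined by $\zeta_l=0$ for $l<k$. We have $uG^k=G^{k+24}$. The multiplicity of the exponent $\al_k$ is $n_k:=\dim\Gr_V^k\Om_h$, and $n_k=n_{48-k}$.

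Let $\Res:\Om_h\to\C$ be the Grothendieck residue. We normalize $S_K$ so that $S_K([p],[q])\equiv\Res(pq)\,u^4$ mod $u^5$. Then (see \cite{Sa2}, \cite{He2})
$$h\,V^k\Om_h\subset V^{k+24}\Om_h,\qquad\Res(V^k\Om_h\cdot V^l\Om_h)=0\ \ (k+l>48),\leqno(1.1.1)$$
and the induced pairing of $\Gr_V^k\Om_h$ with $\Gr_V^{48-k}\Om_h$ is perfect.

In a $\mu$-constant family $h_s$ the $G^k$ form local systems, and $t$, $u$, $S_K$ are flat. For $p$ independent of $s$, the $[p]_k$ are holomorphic in $s$, and
$$\dd_s[p]=-u^{-1}[(\dd_sh_s)\,p],\leqno(1.1.2)$$
see \cite{Sa3} and \cite[(1.1.2)]{Sa4}.

\itm{1.2. Newton polyhedra.} Assume that $h$ is convenient and non-degenerate \cite{Ko}. Write the equations of the compact facets of its Newton polyhedron as $\ell=24$, with $\ell$ in a set $L$ of linear forms. These will have positive integer coefficients. A monomial is identified with its exponent vector, and $\ell(\om)$ means $\ell(1,1,1,1)$. Define the {\it level} of a monomial $p$ by
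$$\lv(p):=\min_{\ell\in L}\bigl(\ell(p)+\ell(\om)\bigr)-24.$$
By \cite{Sa1}, \cite{VK} we have $[p]\in V^{\lv(p)}G$, and
$$V^k\Om_h\ \hbox{is spanned by the monomials of level}\ges k.\leqno(1.2.1)$$
In particular, multiplication by a variable maps $V^k\Om_h$ into $V^{k+1}\Om_h$. We call $[p]_{\lv(p)}$ the {\it leading term} of $p$.

Let $\nu:=\min_\ell\ell/24$ be the Newton degree, and let $\Sp(h)$ be the sum of $t^\al$ over the exponents $\al$. By the same papers we have, in any number $n$ of variables,
$$\Sp(h)=\sum_I(-1)^{n-|I|}Q_I,\qquad Q_I:=(1-t)^{|I|}\sum_{m\in\N^I}t^{\nu(m)},\leqno(1.2.2)$$
where $I$ runs over the sets of variables. For $n=2$ this says that the exponents $\les1$ are the values $\nu(i,j)\les1$ at the points of $\Z_{>0}^2$.

\itm{Lemma 1.3.} {\it Add to $h$ a variable linear combination of monomials $m$ such that $\ell(m)>24$ for all $\ell\in L$. In this family the leading terms of all monomials are constant, and so is $\Gr_VH''_h\subset\bigoplus_kG^k$.}

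\pf We have $\lv(mp)>\lv(p)+24$, so the first assertion follows from (1.1.2). By (1.2.1), the leading terms generate $\Gr_VH''_h$ over $\C[u]$. \qed

\itm{1.4. Very good sections.} Assume that $n_k=0$ unless $8\les k\les40$. Put $\mathcal N:=t-\al_ku$ on $G^k$. Deligne's splitting of the Hodge filtration gives a graded subspace $\La=\bigoplus_k\La^k$ of $\bigoplus_kG^k$ such that $\dim\La^k=n_k$ and
$$\Gr_VH''_h=\La[u],\qquad\mathcal N\La^k\subset\La^{k+24},\qquad S_K(\La,\La)\subset\C\,u^4,\leqno(1.4.1)$$
see \cite[2.8 and Section 3]{Sa2}, \cite[Section 5]{He1}. For any such $\La$ we have the decomposition $G=H''_h\oplus u^{-1}\La[u^{-1}]$, compatible with $V$. Let $\si:\La\to H''_h$ be the projection. By the assumption on the $n_k$, it has the form
$$\si(e)=e+u^{-1}\Ga e\quad\hbox{with}\quad\Ga\La^k\subset\textstyle\bigoplus_{l>k+24}\La^l.\leqno(1.4.2)$$
In particular, $\si$ is the identity on $\La^k$ for $k\ges16$. Let $\bar e\in\Om_h$ be the class of $\si(e)$. Then $e\mapsto\bar e$ is a filtered isomorphism, and $\si$ maps a basis of $\La$ to a $\C\{\!\{u\}\!\}$-basis of $H''_h$.

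By (1.4.1) and (1.4.2), $S_K(\si e,\si e')$ differs from $S_K(e,e')$ only by powers of $u$ lower than $u^4$. These cannot occur on $H''_h$. Hence
$$S_K(\si e,\si e')=S_K(e,e')=\langle e,e'\rangle\,u^4\quad\hbox{with}\quad\langle e,e'\rangle:=\Res(\bar e\,\bar e').\leqno(1.4.3)$$
This form pairs $\La^k$ only with $\La^{48-k}$.

Let $A_1$ be $\al_k$ on $\La^k$. Since $tu^{-1}=u^{-1}t-1$ and $\mathcal N\Ga=0$, we get (0.1) with
$$A_0=\mathcal N+[A_1,\Ga]-\Ga.$$
Modulo $u$, the action of $t$ is multiplication by $h$. Thus
$$\be(e,e'):=\langle A_0e,e'\rangle=\Res(h\,\bar e\,\bar e')$$
is a symmetric form. Put $\ga(e,e'):=\langle\Ga e,e'\rangle$. For $e\in\La^k$ and $e'\in\La^l$ we have
$$\be(e,e')=\begin{cases}0&\hbox{if }k+l>24,\\ \langle\mathcal Ne,e'\rangle&\hbox{if }k+l=24,\\ \frac{24-k-l}{24}\,\ga(e,e')&\hbox{if }k+l<24.\end{cases}\leqno(1.4.4)$$

\itm{Proposition 1.5.} {\it Let $f,g$ be as in $1.4$, with the same exponents. If there is a graded isomorphism $\La_f^{\les16}\cong\La_g^{\les16}$ preserving $\be$, then Theorem~$1$\,{\rm(ii)} holds for $f,g$.}

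\pf Extend the isomorphism arbitrarily in degrees $16<k<24$, by an isometry in degree $24$, and by duality in degrees $k>24$. The extension preserves $A_1$ and $\langle\,,\rangle$. It also preserves $\be$, which vanishes if one argument has degree $>16$. So it intertwines the two maps $A_0$.

By (0.1) and (1.4.3), the induced $\C\{\!\{u\}\!\}$-linear isomorphism commutes with $t$ and preserves $S_K$. It is $\C\{t\}$-linear by Krull's intersection theorem. \qed

\hd{2. Two families of polynomials}
This section shows that the two families have the same exponents, and computes some residues in their Jacobian rings.

\itm{Notation 2.1.} With all parameters in $\C^*$, put
$$\aligned f_0&=x^3y^3+x^4y^2+y^{12}+c\,x^{24}+\ep\,xy^{10}+z^2+w^2,\\
g_0&=a\,(xyw+z^3+x^2z^2+z^2w+y^{12}+b\,x^{12}+c\,w^{12}+\ep\,y^9z).\endaligned$$
The parameters $c,\ep$ of $f_0$ are independent of those of $g_0$. The set $L$ for $f_0$ consists of
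$$\ell_1=(6,2,12,12),\qquad\ell_2=(4,4,12,12),\qquad\ell_3=(1,10,12,12).$$
For $g_0$ it consists of the following seven forms. Each facet has the vertex $xyw$, and the other three vertices are listed.
$$\begin{array}{ll@{\qquad}ll}
\ell_1=(4,2,8,18):&z^3,\,x^2z^2,\,y^{12}&\ell_5=(4,12,8,8):&z^3,\,x^2z^2,\,z^2w\\
\ell_2=(2,2,10,20):&x^2z^2,\,x^{12},\,y^{12}&\ell_6=(2,18,10,4):&x^2z^2,\,z^2w,\,x^{12}\\
\ell_3=(14,2,8,8):&z^3,\,z^2w,\,y^{12}&\ell_7=(2,20,11,2):&z^2w,\,x^{12},\,w^{12}\\
\ell_4=(20,2,11,2):&z^2w,\,w^{12},\,y^{12}&&
\end{array}$$
Indeed, each form exceeds $24$ on the remaining monomials of $g_0$. The cones over the listed triangles cover the three faces of the positive orthant on which the exponent of $x$, $y$ or $w$ is zero. Hence the cones over the seven facets cover the orthant.

In both cases the facets are simplices, and only their vertices occur on the Newton boundary. So $f_0$ and $g_0$ are convenient and non-degenerate, and have isolated singularities. To treat them together, define monomials $C,E,q$ by
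$$(C,E,q):=\begin{cases}(x^{24},\,xy^{10},\,xy)&\hbox{for }f_0,\\ (w^{12},\,y^9z,\,z)&\hbox{for }g_0.\end{cases}$$
Their levels are $35$, $34$, $16$ respectively, and $E$ lies above the Newton boundary.

\itm{Proposition 2.2.} {\it The polynomials $f_0$ and $g_0$ have the same exponents, and $\mu=55$. The nonzero $n_k$ with $k\les24$ are}
$$\begin{array}{c|ccccccccccccccc}k&8&10&12&13&14&15&16&17&18&19&20&21&22&23&24\\ \hline n_k&1&1&2&1&2&1&3&1&3&1&4&1&3&1&5\end{array}$$

\pf For $f_0$, the table is the list of the values $\les24$ of
$$\min(6i+2j,\,4i+4j,\,i+10j)\qquad(i,j>0).$$

For $g_0$, multiplication by $xyw$ raises $\nu$ by exactly $1$, since $xyw$ lies on every facet. Every monomial is uniquely a power of $xyw$ times a monomial not divisible by $xyw$. So for $K\subset\{z\}$, with $J$ running over subsets of $\{x,y,w\}$, inclusion and exclusion give
$$Q_{K\cup\{x,y,w\}}=\sum_{|J|=2}Q_{K\cup J}-(1-t)\sum_{|J|=1}Q_{K\cup J}+(1-t)^2Q_K.$$
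Therefore
$$\sum_J(-1)^{3-|J|}Q_{K\cup J}=t\sum_{|J|=1}(Q_{K\cup J}-Q_K)+(t+t^2)\,Q_K.$$
Subtract the case $K=\emptyset$ from the case $K=\{z\}$. By (1.2.2),
$$t^{-1}\Sp(g_0)=\Sp(X)+\Sp(Y)+\Sp(W)+(1+t)\,\Sp(z^3),\leqno(2.2.1)$$
where $X=z^3+x^2z^2+x^{12}$, $Y=z^3+y^{12}$, $W=z^3+z^2w+w^{12}$. The exponents $\les1$ of the four terms, multiplied by $24$, are
$$\begin{array}{ll}X:&12,14,\dots,24;\ \ 20,24,\\ Y:&10,12,\dots,24;\ \ 18,20,22,24,\\ W:&13,15,\dots,23;\ \ 24,\\ (1+t)\,\Sp(z^3):&8,16.\end{array}$$
This gives the same table. The other $n_k$ follow by symmetry. \qed

\medskip
Thus monomials of level $>40$ vanish in the Jacobian rings. In both cases the monomials of level $\les12$ are $1$ (level $8$), $y$ (level $10$), and $x,y^2$ (level $12$). The only monomial of level $13$ is $x^2$ for $f_0$, and $w$ for $g_0$. So these monomials give bases of the corresponding $\Gr_V^k\Om_h$, and $V^{10}\Om_h$ is the maximal ideal.

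\itm{Proposition 2.3.} {\it For $h=f_0$ and $h=g_0$, the following hold in $\Om_h$.

{\rm(i)} $hy\in V^{36}$.

{\rm(ii)} The residues of $hq$, $hx^2$, $hy^3$ are nonzero.

{\rm(iii)} $C\notin V^{36}$ and $E\notin V^{35}$. For $h=g_0$ we also have $x^{13}\notin V^{37}$.}

\pf {\it The case $h=f_0$.} Here $z=w=0$ in $\Om_h$, and
$$\lv(x^iy^j)=\min(6i+2j+8,\ 4i+4j+8,\ i+10j+11).$$
Subtracting from $h$ its derivative along the Euler field with weights $\ell_1/24$, we get
$$h=-\tfrac16x^4y^2-5c\,x^{24}-\tfrac{\ep}{12}\,xy^{10}\quad\hbox{in }\Om_h.$$
This implies (i). The relations $x\dd_xh=y\dd_yh=0$ read
$$3x^3y^3+4x^4y^2+24c\,x^{24}+\ep\,xy^{10}=0,\qquad3x^3y^3+2x^4y^2+12y^{12}+10\ep\,xy^{10}=0.$$
Multiply them by $xy$ and by $x^2$, and drop the monomials of level $>40$. With $\rho:=x^5y^3$ we obtain
$$xy^{13}=\tfrac16\rho,\qquad x^6y^2=-\tfrac32\rho,\qquad c\,x^{26}=\tfrac18\rho,$$
and hence
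$$hq=-\tfrac16\rho,\qquad hx^2=-\tfrac38\rho,\qquad hy^3=-\tfrac{\ep}{72}\rho,\qquad Ey^3=\tfrac16\rho.$$

The monomials in $x,y$ of level $35$ are $x^{24}$ and $x^{14}y$. The second vanishes by the relation $x^{10}\dd_yh=0$. So $C=x^{24}$ spans $\Gr_V^{35}$. Since $x^2$ spans $\Gr_V^{13}$, we get $\Res(x^{26})\ne0$, that is, $\Res(\rho)\ne0$. This proves (ii). Finally $E\notin V^{35}$ by (1.1.1), because $y^3\in V^{14}$.

\smallskip
{\it The case $h=g_0$.} We may assume $a=1$. The relations are
$$yw=-2xz^2-12b\,x^{11},\quad xw=-12y^{11}-9\ep\,y^8z,\quad xy=-z^2-12c\,w^{11},\leqno(2.3.1)$$
$$3z^2+2x^2z+2zw+\ep\,y^9=0.\leqno(2.3.2)$$
The following monomials have level $>40$, and so vanish:
$$x^{12}z,\quad zw^{12},\quad y^9z^2,\quad x^2y^9z,\quad y^9zw.$$
One application of (2.3.1) turns each of the next six into a combination of monomials of level $>40$. So they vanish too:
$$xz^2w,\quad yz^2w,\quad x^{12}y,\quad x^{12}w,\quad xw^{12},\quad yw^{12}.$$
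Using (2.3.1) again, we get $x^3yw=x^2w\cdot xy=0$ and $xyw^2=xw\cdot yw=0$.

Put $\rho:=z^3w$. Multiplying the three relations (2.3.1) by $xz$, $yz$, $zw$ respectively gives $x^2z^3=\frac12\rho$ and $y^{12}z=\frac1{12}\rho$. Multiplying (2.3.2) by $x^2z$ and by $zw$ gives $x^4z^2=-\frac34\rho$ and $z^2w^2=-\frac32\rho$. Multiplying the first relation in (2.3.1) by $x^3$ and the last by $w^2$ then gives
$$b\,x^{14}=c\,w^{13}=\tfrac18\rho.$$
The Euler field with weights $\ell_1/24$ yields
$$h=-\tfrac5{12}z^2w-b\,x^{12}-8c\,w^{12}-\tfrac{\ep}{12}\,y^9z\quad\hbox{in }\Om_h.$$
Therefore $hy=-\frac{\ep}{12}y^{10}z\in V^{36}$, and
$$hq=-\tfrac5{12}\rho,\qquad hx^2=-\tfrac18\rho,\qquad hy^3=-\tfrac{\ep}{144}\rho,\qquad Ey^3=\tfrac1{12}\rho.$$

Call a monomial {\it reduced} if it contains at most one of $x,y,w$. A substitution (2.3.1) never lowers the level, because $xyw$ lies on every facet. It strictly raises the degree for the weights $(1,1,2,1)$. As $\Om_h$ is Artinian, it follows that
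$$V^k\Om_h\ \hbox{is spanned by the reduced monomials of level}\ges k.\leqno(2.3.3)$$
The levels of $x^iz^j$ and $y^iz^j$ are even, and
$$\lv(w^iz^j)=\min(8i+8j+8,\ 2i+11j+11).$$
So $C=w^{12}$ is the only reduced monomial of level $35$, and it spans $\Gr_V^{35}$. Since $w$ spans $\Gr_V^{13}$, we get $\Res(\rho)\ne0$. This proves (ii). The rest of (iii) follows from (1.1.1), since $Ey^3$ and $x^{13}\cdot x$ have nonzero residues. \qed

\hd{3. A common normal form}
This section determines the form $\be$ for both families, after a suitable deformation by terms of higher order.

\itm{3.1. Differential equations.} Let all the coefficients of $f_0$, or of $g_0$, vary independently. Thus $h=\sum_vc_v\,v$, where $v$ runs over $E$ and the vertices of the Newton polyhedron, and $c_v\ne0$ at the vertices. Put $\theta_v:=c_v\,\dd/\dd c_v$. For a monomial $p$, a linear form $\ell$, and distinct $v_1,\dots,v_r$, we have
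$$\sum_v\ell(v)\,\theta_v[p]=-\bigl(\ell(p)+\ell(\om)\bigr)[p],\qquad\sum_v\theta_v[p]=-\dd_tt\,[p],\leqno(3.1.1)$$
$$\theta_{v_1}\cdots\theta_{v_r}[p]=(-u)^{-r}\,[c_{v_1}v_1\cdots c_{v_r}v_r\,p].\leqno(3.1.2)$$
These follow from (1.1.2). For the first one we also use $u[d\eta]=[dh\wedge\eta]$, where $\eta$ is the contraction of $p\,\om$ with the Euler field of weights $\ell$. These are the relations underlying the hypergeometric systems of \cite{GKZ}.

\itm{Lemma 3.2.} {\it We have $[1]_9=0$ in both families.}

\pf Put $\zeta:=[1]_9$. By (3.1.2), $\theta_v\zeta=0$ whenever $\lv(v)\ges34$. This applies to $C$ and $E$, and for $g_0$ also to $x^{12}$. As $\dim G^9=n_{33}=1$, the operator $24\,\dd_tt$ acts on $G^9$ as $33$. So (3.1.1) gives
$$\sum_v(\ell(v)-24)\,\theta_v\zeta=\zeta\quad\hbox{if }\ \ell(\om)=32.$$

For $f_0$, the forms $\ell_1,\ell_2$ give $4\,\theta_{x^4y^2}\zeta=24\,\theta_{y^{12}}\zeta=\zeta$. On the other hand $\theta_{x^4y^2}\theta_{y^{12}}\zeta=0$ by (3.1.2), since $\lv(x^4y^{14})=60>9+48$. Hence $\zeta=0$.

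For $g_0$, the forms $\ell_1,\ell_3,\ell_5$ give
$$10\,\theta_{z^2w}\zeta=20\,\theta_{x^2z^2}\zeta=120\,\theta_{y^{12}}\zeta=\zeta.$$
The product of these three operators kills $\zeta$, since $\lv(x^2y^{12}z^4w)=90>9+72$. So again $\zeta=0$. \qed

\medskip
For $k<32$ we have $\La^k=\Gr_V^kH''_h$. Let $e_8,e_{10},e_{12},e'_{12}\in\La$ be the leading terms of $1,y,y^2,x$ respectively. Then
$$\bar e_8\in1+V^{10},\quad\bar e_{10}\in y+V^{12},\quad\bar e_{12}\in y^2+V^{13},\quad\bar e'_{12}\in x+V^{13}.$$

\itm{Proposition 3.3.} {\it For $h=f_0$ and $h=g_0$ we have
$$\be(e_8,\La^{15})=\be(e_{10},\La^{13})=\be(e_{10},\La^{14})=\be(e_{12},\La^{12})=0,\leqno(3.3.1)$$
$$\be(e_8,\La^{16})\ne0,\qquad\be(e'_{12},e'_{12})\ne0,\qquad\be(e_{10},e_{12})\ne0.\leqno(3.3.2)$$
Fix any $a,b$ in the case of $g_0$. Then for $(c,\ep)$ in a dense open subset of $(\C^*)^2$ we also have}
$$\be(e_8,\La^{13})\ne0,\qquad\be(e_8,\La^{14})\ne0.\leqno(3.3.3)$$

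\pf By Proposition~2.3\,(i) and (1.1.1), we have $h\bar e_{10}\in V^{36}$, and both $hy^2$ and $h\bar e_{12}$ lie in $V^{37}$. This gives (3.3.1), except for its first term. It also gives
$$\be(e_{10},e_{12})=\Res(h\bar e_{10}\,y^2)=\Res(hy^3).$$
By (1.1.1) we have $\be(e'_{12},e'_{12})=\Res(hx^2)$ and $\Res(h\bar e_8\,q)=\Res(hq)$, where $q\in V^{16}$. So (3.3.2) follows from Proposition~2.3\,(ii).

There is $\kappa\in\C$ with $[1]\equiv\si(e_8)+\kappa\,\si(e_{10})$ mod $V^{12}G$. Since $\be(e_{10},\La^{13})=0$, we have $\si(e_{10})\equiv e_{10}$ mod $V^{12}G$. Hence
$$[1]_9=u^{-1}(\Ga e_8)_{33},\qquad[1]_{10}=u^{-1}(\Ga e_8)_{34}+\kappa\,e_{10},\qquad[1]_{11}=u^{-1}(\Ga e_8)_{35}.$$
By (1.4.4) and Lemma~3.2, the first term of (3.3.1) vanishes. Moreover (3.3.3) is equivalent to
$$[1]_{11}\ne0,\qquad[1]_{10}\wedge e_{10}\ne0.$$
Both expressions are holomorphic in $(c,\ep)$, and $e_{10}$ does not depend on $\ep$ by Lemma~1.3. By (1.1.2), their derivatives in $c$ and in $\ep$ respectively are nonzero multiples of
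$$u^{-1}[C]_{35},\qquad u^{-1}[E]_{34}\wedge e_{10}.$$
These are nonzero by Proposition~2.3\,(iii). So neither expression vanishes identically. \qed

\itm{Theorem 3.4.} {\it Let $h=f_0$ or $g_0$ satisfy $(3.3.3)$. One can add to $h$ a linear combination of four monomials of degree $\ges3$, lying above the Newton boundary, so that the following holds. There is a homogeneous basis of $\La^{\les16}$ containing vectors $v_8,v_{10},v_{12},v'_{12},v_{13},v_{14},v_{16}$ of the indicated degrees, such that $\be=1$ on the unordered pairs
$$(v_8,v_{12}),\ \,(v_8,v_{13}),\ \,(v_8,v_{14}),\ \,(v_8,v_{16}),\ \,(v_{10},v_{10}),\ \,(v_{10},v_{12}),\ \,(v'_{12},v'_{12}),$$
and $\be=0$ on all other pairs of basis vectors.}

\pf Choose monomials $m_1,\dots,m_4$ of levels $36,36,38,40$ giving a basis of $\Gr_V^{\ges36}\Om_h$. They have degree $\ges3$, since monomials of degree $\les2$ have level $\les32$. As $\ell(\om)\les35$, we have $\ell(m_i)\ges25$ for all $\ell\in L$. So Lemma~1.3 applies to
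$$h_s:=h+\textstyle\sum_is_im_i\qquad(s\in\C^4).$$
We can therefore use the same $\La$ for all $s$. The operator $\mathcal N$, the form $\langle\,,\rangle$ and the vectors $e_8,e_{10},e_{12},e'_{12}$ are constant, and only $\Ga$ varies.

By (1.4.2) we have $u\,\dd_{s_i}\si(e)=(\dd_{s_i}\Ga)e=\si((\dd_{s_i}\Ga)e)$. By (1.1.2) and the Leibniz rule, the class of the left-hand side in $\Om_{h_s}$ is $-m_i\bar e$. Hence
$$\dd_{s_i}\ga(e,e')=-\Res(m_i\,\bar e\,\bar e').\leqno(3.4.1)$$

Let $e\in\La^k$ and $e'\in\La^l$ with $k\les l$. The product $\bar e\,\bar e'$ lies in $V^{13}$ unless $(k,l)$ is one of
$$(8,8),\quad(8,10),\quad(8,12),\quad(10,10).$$
So all other components of $\be$ are independent of $s$, and (3.3.1)--(3.3.3) remain true. By (3.3.1) and (3.3.2) we can add to $e'_{12}$ a constant multiple of $e_{12}$ so that $\be(e_{10},e'_{12})=0$. This does not change $\be(e'_{12},e'_{12})$.

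For $e\in\La^l$, the derivative $\dd_{s_i}\ga(e_8,e)$ vanishes if $\lv(m_i)+l>48$. If $\lv(m_i)+l=48$, it is minus the pairing of $e$ with the leading term of $m_i$, and is constant. Thus the map
$$s\longmapsto\bigl(\ga(e_8,e_{12}),\ \ga(e_8,e'_{12}),\ \ga(e_8,e_{10}),\ \ga(e_8,e_8)\bigr)$$
is block triangular with constant invertible diagonal blocks. It is therefore a bijection of $\C^4$.

Moreover $\bar e_{10}^{\,2}\equiv y^2\equiv\bar e_8\bar e_{12}$ mod $V^{13}$. So $\ga(e_{10},e_{10})-\ga(e_8,e_{12})$ is constant by (3.4.1). We can thus choose $s$ with
$$\ga(e_8,e'_{12})=\ga(e_8,e_{10})=\ga(e_8,e_8)=0,\qquad\ga(e_8,e_{12})\ne0,\qquad\ga(e_{10},e_{10})\ne0.$$

Rescale $e_{10},e_{12},e_8,e'_{12}$, in this order, to obtain $v_{10},v_{12},v_8,v'_{12}$. The spaces $\La^{13},\dots,\La^{16}$ pair only with $\La^8$. The functional $\be(v_8,\cdot)$ is nonzero on $\La^{13},\La^{14},\La^{16}$, and zero on $\La^{15}$. Bases adapted to this functional complete the required basis. \qed

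\hd{4. Mixed Hodge structures}
This section shows that the rational mixed Hodge structures depend on two numbers, which can be matched. Theorem~1 then follows.

\itm{Notation 4.1.} Let $h$ belong to one of the families in 3.1. Let $H$ be its vanishing cohomology with rational coefficients, $T$ the monodromy, and $N$ the logarithm of the unipotent part of $T$. The weight filtration is determined by $T$.

We identify $H_\C$ with $\bigoplus_{0<k\les24}G^k$ as in \cite{ScSt}. By that paper and Proposition~2.2, the Hodge filtration is
$$F^1=H_\C,\qquad F^2=\textstyle\bigoplus_{0<k\les24}\Gr_V^kH''_h,\qquad F^3=0.$$
The part $H_{\ne1}$ with eigenvalues $\ne1$ carries a flat rational symplectic form $S$, invariant under $T$, for which $F^2$ is Lagrangian.

The fundamental group of the space of coefficients is free abelian, with one generator for each vertex. It acts on $H$, and its image contains $T$. We denote the joint generalized eigenspaces by $H[\la]\subset H_\C$, where $\la=(\la_v)$ is indexed by the vertices and is taken modulo $\Z$. The sign is fixed as follows: $H[\la]$ contains the values of the single-valued sections of the form $\prod_vc_v^{-\la_v}$ times a polynomial in the $\log c_v$ with flat coefficients.

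For a monomial $p$, write the exponent vector of $p\cdot xyzw$ as $\sum_v\la_v(p)\,v$, where the $\la_v(p)\ges0$ are supported on the vertices of one facet. The argument for the next lemma is familiar from the theory of hypergeometric systems, compare \cite{BH}.

\itm{Lemma 4.2.} {\it If $\lv(p)\les24$, the leading term $\zeta$ of $p$ lies in $H[\la(p)]$.}

\pf We have $\theta_E\zeta=0$ by Lemma~1.3. Put $D_v:=\theta_v+\la_v(p)$ for the vertices $v$, and let $J$ be the support of $\la(p)$. By (3.1.1), $\sum_v\ell(v)D_v\zeta=0$ for every linear form $\ell$.

Let $I$ be a set of vertices disjoint from $J$, such that no facet contains $I\cup J$. Then the level of $p\prod_{v\in I}v$ exceeds $\lv(p)+24|I|$. So $\prod_{v\in I}D_v\,\zeta=0$ by (3.1.2).

A common zero $(d_v)$ of all these polynomials in the commuting operators $D_v$ is supported on one facet, and satisfies $\sum_vd_v\,v=0$. The vertices of a facet are linearly independent, so $(d_v)=0$. By the Nullstellensatz, a power of each $D_v$ kills $\zeta$. Hence $\zeta$ has the form described in 4.1. \qed

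\itm{Proposition 4.3.} {\it For any $f_0$ there are $a,b\in\C^*$ such that, for all values of the parameters $c,\ep$ of $g_0$, Theorem~$1$\,{\rm(iii)} holds for $f_0,g_0$.}

\pf By Lemma~4.2, $F^2$ is the direct sum of the spaces $F^2[\la]:=F^2\cap H[\la]$. On $H_{\ne1}$ the form $S$ pairs $H[\la]$ with $H[-\la]$, so
$$\dim H[\la]=\dim F^2[\la]+\dim F^2[-\la].\leqno(4.3.1)$$
If both terms on the right are nonzero, their degrees $k$ and $24-k$ belong to $\{8,10,12,14,16\}$. By Proposition~2.2, (1.2.1) and (2.3.3), a basis of $F^2$ in these degrees is given by the monomials in the following table. It also gives $\la(p)$ modulo $\Z$, with the vertices in brackets. For $f_0$ we omit the common summand $\frac12(z^2)+\frac12(w^2)$.
$$\begin{array}{l|l|l}p&f_0&g_0\\ \hline
y^i\ \ (0\les i\les4)&\frac13(x^3y^3)+\frac i{12}(y^{12})&\frac13(z^3)+\frac i{12}(y^{12})\\[2pt]
q&\frac23(x^3y^3)&\frac23(z^3)\\[2pt]
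x^{2j+1}\ \hbox{resp.}\ x^{j+1}\ \ (0\les j\les2)&\frac12(x^4y^2)+\frac j{12}(x^{24})&\frac12(x^2z^2)+\frac j{12}(x^{12})\end{array}$$

The only opposite pairs are $\la(1)=-\la(q)$ and $\la(x)=-\la(x)$. We get a decomposition over $\Q$, compatible with $T$ and $F^2$,
$$H=H^{(0)}\oplus H^{(2)}\oplus H^{(3)},\qquad H^{(2)}_\C=H[\la(x)],\qquad H^{(3)}_\C=H[\la(1)]\oplus H[\la(q)],$$
where $H^{(0)}_\C$ is the sum of the other $H[\la]$. The three displayed eigenspaces have dimension $2$, and each meets $F^2$ in a line.

By (1.4.4), (3.3.1) and (3.3.2), $N$ has rank $3$, and it kills neither $e_8$ nor $e'_{12}$. Since $N$ is rational, it is nonzero on all three eigenspaces, and hence zero on $H^{(0)}$.

\smallskip
{\it The summand $H^{(0)}$.} We show that it is the same for all $f_0$ and $g_0$. Decompose it by the order $d$ of the eigenvalues of $T$.

If $d\ne2,12$, each eigenspace of $T$ on $H^{(0)}_\C$ is either contained in $F^2$ or meets it in $0$. Its dimension, and which case occurs, are determined by the $n_k$. So any isomorphism of $\Q[T]$-modules preserves $F^2$.

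For $d=12$ we have a vector space of dimension $3$ over $\Q(e^{2\pi i/12})$. The line $H[\la(y)]$ and its Galois conjugates give a subspace $M$ of dimension $1$, and the other eigenspaces give a complement $M'$. In the degrees $k=2,10,14,22$, the space $F^2$ is the corresponding part of $0,\,M_\C,\,M'_\C,\,M_\C\oplus M'_\C$ respectively. This description is the same in all cases.

For $d=2$ we have a rational plane with $T=-1$. The line $F^2=H[\la(y^2)]$ is an eigenline of a rational automorphism of order $6$. Such a Hodge structure is unique up to isomorphism.

\smallskip
{\it The other two summands.} Choose $\eta\in H^{(2)}$ with $N\eta\ne0$. Choose $\xi\in H[\la(1)]$, defined over $\Q(\sqrt{-3})$, with $N\xi\ne0$. The number $S(\xi,\bar\xi)$ is purely imaginary, and $S(\xi,N\bar\xi)$ is real and nonzero. After adding a multiple of $N\xi$ to $\xi$, we may therefore assume $S(\xi,\bar\xi)=0$. Since $F^2$ is Lagrangian, there are $\tau_2,\tau_3\in\C$ with
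$$F^2H^{(2)}_\C=e^{\tau_2N}\,\C\eta,\qquad F^2H^{(3)}_\C=e^{\tau_3N}(\C\xi\oplus\C\bar\xi).$$
So $(\tau_2,\tau_3)$ modulo $\Q^2$ determines $(H,T,F)$ up to isomorphism. It remains to see that $g_0$ attains every such class, when $\eta$ and $\xi$ are continued flatly.

Let first $a=1$. The monomials $x^{12},w^{12},E$ have level $>32$, and $xw^{12},xE$ have level $>36$. By (1.1.2), $\tau_3$ is constant and $\tau_2$ is independent of $c,\ep$. So $\tau_2$ is an entire function of $\log b$. It is not constant, because
$$\dd_b[x]_{12}=-u^{-1}[x^{13}]_{36}\notin F^2$$
by Proposition~2.3\,(iii). By Picard's theorem, $\tau_2-\tau_3$ attains every class modulo $\Q$.

Finally $a\,\dd_a[p]=-\dd_tt\,[p]$. So varying $a$ adds the same arbitrary number $\pm(\log a)/2\pi i$ to $\tau_2$ and $\tau_3$. \qed

\itm{4.4. Proofs of Theorem 1 and Corollary 1.} Choose the parameters of $f_0$ so that (3.3.3) holds; these are $c',\ep'$. Choose $a,b$ by Proposition~4.3, and then $c,\ep$ so that (3.3.3) holds for $g_0$. Let $f=f_0+\varphi$ and $g=g_0+\psi$ be given by Theorem~3.4.

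Assertion (i) holds because $\varphi$ and $\psi$ have order $\ges3$. Assertion (ii) follows from Propositions~1.5 and 2.2 and Theorem~3.4. By Lemma~1.3, adding $\varphi$ and $\psi$ does not change the mixed Hodge structures, so (iii) holds. The form in Theorem~3.4 has rank $5$, and the Tjurina number is therefore $55-5=50$.

By the Thom-Sebastiani theorem \cite{ScSt}, the Brieskorn lattice of a sum in disjoint variables is the tensor product over $\C\{\!\{u\}\!\}$, with $t$ acting as $t\otimes1+1\otimes t$. For the first assertion of the corollary, add $n-4$ cubes of new variables to $f$ and $g$. For the second, take the sum of $r-j$ copies of $f$ and $j$ copies of $g$, where $0\les j\les r$. \qed

\hd{5. An example and some remarks}
This section gives a smaller pair with equal spectra, and discusses the limits and the origin of the construction.

\itm{Example 5.1.} The polynomials
$$x^6+x^2y^4+y^{12}+z^2+w^2,\qquad xyw+z^3+z^2w+x^6+y^6+w^6$$
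have the same spectrum, with $\mu=31$. The facets of the second are given by
$$(4,4,8,16),\quad(12,4,8,8),\quad(16,4,10,4),\quad(4,12,8,8),\quad(4,16,10,4).$$
All of them contain $xyw$. So (2.2.1) holds with $X=z^3+x^6$, $Y=z^3+y^6$, $W=z^3+z^2w+w^6$. For the first polynomial one lists the values of $\min(4i+4j,\,8i+2j)$ for $i,j>0$. In both cases the nonzero $n_k$ with $k\les24$ are
$$\begin{array}{c|cccccccc}k&8&12&14&16&18&20&22&24\\ \hline n_k&1&2&1&3&1&4&1&5\end{array}$$

\itm{Remark 5.2.} For fixed $n$, the spectrum determines the parity of the corank. Indeed, let $h_2$ be the quadratic part of $h$. By \cite{AC}, the Lefschetz number of $T^2$ is twice the Euler characteristic of $\{h_2\ne0\}\subset{\mathbb P}^{n-1}$. This Euler characteristic is $1$ if the rank of $h_2$ is odd, and $0$ otherwise.

For $n\les3$ the spectrum determines the corank itself. Corank $0$ means $\mu=1$. For $n=3$, the minimal exponent is $>1$ in corank $1$ and $\les1$ in corank $3$. We do not know whether the spectrum determines the multiplicity for $n=3$.

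\itm{Remark 5.3.} Replace the terms $z^2w+c\,w^{12}$ of $g_0$ by $zw$, and $x^{12}$ by $x^{24}$. Eliminating $z=-xy$ gives a polynomial of the same shape as $f_0$. In terms of (2.2.1), the equality of the exponents is the relation
$$\Sp(z^3+z^2w+w^{12})+\Sp(z^3+x^2z^2+x^{12})=\Sp(z^3+zw)+\Sp(z^3+x^2z^2+x^{24}).$$
The term $\ep E$ plays no role in it, but it is used twice for the Brieskorn lattices. It ensures that $\be(e_8,\La^{14})\ne0$ in both families. It also makes $\be(e_{10},e_{12})$ nonzero, which allows us to remove $\be(e_{10},e'_{12})$ by a change of basis. This change of basis need not preserve the rational structure, which is why (ii) and (iii) of Theorem~1 are given by different isomorphisms.

\begin{thebibliography}{GKZ}
\bibitem[AC]{AC} A'Campo, N., La fonction z\^eta d'une monodromie, Comment.\ Math.\ Helv.\ 50 (1975), 233--248.
\bibitem[BH]{BH} Borisov, L.\ and Horja, R.P., Mellin-Barnes integrals as Fourier-Mukai transforms, Adv.\ Math.\ 207 (2006), 876--927.
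\bibitem[Br]{Br} Brieskorn, E., Die Monodromie der isolierten Singularit\"aten von Hyperfl\"achen, Manuscripta Math.\ 2 (1970), 103--161.
\bibitem[FP]{FP} Fern\'andez de Bobadilla, J.\ and Pe\l ka, T., Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families, Ann.\ of Math.\ 200 (2024), 153--299.
\bibitem[GH]{GH} Gauss, F.\ and Hertling, C., $\mu$-constant monodromy groups and Torelli results for the quadrangle singularities and the bimodal series, arXiv:1710.03507.
\bibitem[GKZ]{GKZ} Gelfand, I.M., Kapranov, M.M.\ and Zelevinsky, A.V., Generalized Euler integrals and $A$-hypergeometric functions, Adv.\ Math.\ 84 (1990), 255--271.
\bibitem[He1]{He1} Hertling, C., Classifying spaces for polarized mixed Hodge structures and for Brieskorn lattices, Compositio Math.\ 116 (1999), 1--37.
\bibitem[He2]{He2} Hertling, C., Frobenius Manifolds and Moduli Spaces for Singularities, Cambridge University Press, 2002.
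\bibitem[Ke]{Ke} Kerner, D., Recombination formulae for the spectrum of curve singularities and some applications, arXiv:1403.5789.
\bibitem[Ko]{Ko} Kouchnirenko, A.G., Poly\`edres de Newton et nombres de Milnor, Invent.\ Math.\ 32 (1976), 1--31.
\bibitem[Ma]{Ma} Malgrange, B., Le polyn\^ome de Bernstein d'une singularit\'e isol\'ee, Lect.\ Notes in Math.\ 459, Springer, Berlin, 1975, pp.~98--119.
\bibitem[O1]{O1} OpenAI, Ambiently homeomorphic isolated hypersurfaces of multiplicities two and three, preprint, 2026, github.com/openai/math.
\bibitem[O2]{O2} OpenAI, Ambiently homeomorphic isolated hypersurface germs in $\C^4$ with multiplicities four and five, preprint, 2026, github.com/openai/math.
\bibitem[SK]{SK} Saito, K., Period mapping associated to a primitive form, Publ.\ RIMS, Kyoto Univ.\ 19 (1983), 1231--1264.
\bibitem[Sa1]{Sa1} Saito, M., Exponents and Newton polyhedra of isolated hypersurface singularities, Math.\ Ann.\ 281 (1988), 411--417.
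\bibitem[Sa2]{Sa2} Saito, M., On the structure of Brieskorn lattice, Ann.\ Inst.\ Fourier 39 (1989), 27--72.
\bibitem[Sa3]{Sa3} Saito, M., Period mapping via Brieskorn modules, Bull.\ Soc.\ Math.\ France 119 (1991), 141--171.
\bibitem[Sa4]{Sa4} Saito, M., On the structure of Brieskorn lattices, II, J.\ Singul.\ 18 (2018), 248--271.
\bibitem[ScSt]{ScSt} Scherk, J.\ and Steenbrink, J.H.M., On the mixed Hodge structure on the cohomology of the Milnor fibre, Math.\ Ann.\ 271 (1985), 641--665.
\bibitem[SSS]{SSS} Schrauwen, R., Steenbrink, J.H.M.\ and Stevens, J., Spectral pairs and the topology of curve singularities, Proc.\ Sympos.\ Pure Math.\ 53 (1991), 305--328.
\bibitem[St]{St} Steenbrink, J.H.M., Mixed Hodge structure on the vanishing cohomology, in Real and complex singularities, Sijthoff and Noordhoff, 1977, pp.~525--563.
\bibitem[VK]{VK} Varchenko, A.N.\ and Khovanskii, A.G., Asymptotics of integrals over vanishing cycles and the Newton polyhedron, Soviet Math.\ Dokl.\ 32 (1985), 122--127.
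\bibitem[Za]{Za} Zariski, O., Some open questions in the theory of singularities, Bull.\ Amer.\ Math.\ Soc.\ 77 (1971), 481--491.
\end{thebibliography}
\end{document}
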